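\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sz}[1]{\lVert #1\rVert}

\begin{document}

\title[Smale's sixth problem for five bodies in the plane]{Smale's sixth problem for five bodies in the plane,\\ with a short proof by hand}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof that five bodies in the plane, with arbitrary positive masses, have only finitely many similarity classes of central configurations. The proofs given in 2026 by Tomar, by Chen and Tong, and by Liu and Liu rest on the sixteen limit diagrams of Albouy and Kaloshin and on obstructions of higher order. Ours needs neither, and it uses no computer. An infinite set of central configurations would give a family of complex solutions over a compact Riemann surface. By comparing leading terms, with the lower bound for the potential used by Liu and Liu, we show that the squared distances of the bodies from the centre of mass have no poles. Each body therefore moves on a fixed circle. One differentiation then shows that the mutual distances have no poles either.
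\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $m_1,\dots,m_n$ be positive masses. Distinct points $q_1,\dots,q_n$ of the plane form a \emph{central configuration} when
\begin{equation}\label{eq:cc}
\lambda\,(q_k-c)=\sum_{l\ne k}m_l\,\frac{q_k-q_l}{|q_k-q_l|^3}\qquad(k=1,\dots,n)
\end{equation}
for some real number $\lambda$ and some point $c$. This property is preserved by similarities. The sixth problem on Smale's list \cite{Sma98} is to decide whether the similarity classes of central configurations are always finite in number.

Hampton and Moeckel \cite{HM06} answered the question for four bodies. Albouy and Kaloshin \cite{AK12} answered it for five bodies, apart from a set of masses of codimension two. Tomar \cite{Tom26a} removed this exception, as did Chen and Tong \cite{CT26} and Liu and Liu \cite{LL26}. We give a simpler proof of their result.

\begin{theorem}\label{thm:main}
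Let $m_1,\dots,m_5>0$. The planar central configurations with these masses fall into finitely many similarity classes.
\end{theorem}

The three proofs just cited begin with the classification in \cite{AK12} of the limits of complex solutions into sixteen diagrams. Tomar balances the orders of the mutual distances over the ends of a curve, and uses computer algebra and interval arithmetic to treat the exceptional masses. Chen and Tong study the product of the distances, with computer assistance for diagrams $2$, $3$ and $6$. The work closest to ours is that of Liu and Liu. They exclude diagrams $1$--$8$ one at a time, by a lower bound for the potential together with local analytic reductions, an analysis of degenerate Hessians and polynomial elimination. A fourth preprint, which we have not seen, is mentioned in \cite[\S1.1]{Tom26b}.

We assume no result from these papers, nor any other theorem on central configurations. We do not recover the exact counts at special masses that \cite{Tom26a} also contains.

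\subsection*{The method}
The proof has three parts.

\emph{The curve and its potential.} As in \cite{AK12}, we treat a position $z_k$ and its conjugate $w_k$ as independent variables, and use that the potential $U$ is constant along a curve of solutions. As in \cite{Tom26a,CT26}, we work at the places of a compact model of the curve. From \cite{LL26} we take the idea of excluding a place because the value of $U$ there is smaller than at any real central configuration.

\emph{Distances from the centre of mass.} We look for poles of the functions $\rho_k=z_kw_k$, instead of poles of products of mutual distances. This is the main simplification. The $\rho_k$ are finite wherever no mutual distance tends to infinity, so these places need no analysis at all. They are also finite in diagrams $2$ and $6$, which require obstructions of higher order in the earlier proofs. A coarse sorting of the bodies into rows and columns takes the place of the diagrams. It shows that $\rho_k$ can have a pole only if $\rho_j$ is non-constant for a strictly lighter body $j$. Hence all $\rho_k$ are constant.

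\emph{Bodies on fixed circles.} At a pole of a mutual distance, a group of two or three bodies is now in equilibrium up to the small force of a distant pair. Relative to the coordinates, this force is much larger in the $w$-equations than in the $z$-equations. For bodies on fixed circles the error in the $z$-equations bounds the error in the $w$-equations, which is a contradiction.

To our knowledge the use of the $\rho_k$, the last step and the estimate of Lemma~\ref{lem:three} are new. Other borrowed arguments are credited where they occur.

\subsection*{Organization}
In \S\ref{sec:setup} we construct the curve, and in \S\ref{sec:est} we bound the potential of two and of three bodies. In \S\ref{sec:types} we determine the places at which a distance can be infinite. In \S\ref{sec:circles} we exclude them, and \S\ref{sec:proof} completes the proof.

\section{A curve of central configurations}\label{sec:setup}

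\subsection{The equations}
We scale the masses so that $m_1+\dots+m_5=1$, and put
\[
N=\sum_{k<l}m_km_l .
\]
The scalar products of \eqref{eq:cc} with $m_k(q_k-c)$, summed over $k$, show that $\lambda>0$. We identify the plane with $\C$. After a similarity, $c=0$, $\lambda=1$ and $q_1-q_2>0$; we then call the configuration \emph{normalized}. Put $z_k=q_k$, $w_k=\bar q_k$, $r_{kl}=|q_k-q_l|$, $z_{kl}=z_k-z_l$ and $w_{kl}=w_k-w_l$. With $Z_{kl}=z_{kl}/r_{kl}^3$ and $W_{kl}=w_{kl}/r_{kl}^3$ the equations are
\begin{equation}\label{eq:sys}
z_k=\sum_{l\ne k}m_lZ_{kl},\qquad w_k=\sum_{l\ne k}m_lW_{kl},\qquad r_{kl}^2=z_{kl}w_{kl}.
\end{equation}
We call the first two the \emph{$z$-equation} and the \emph{$w$-equation} of the body $k$.

For a set $S$ of bodies let $U_S$ be the sum of $m_km_l/r_{kl}$ over the pairs in $S$. Fix $o\in S$. We multiply the $z$-equation of $k$ by $m_k$, or by $m_kw_{ko}$, and sum over $k\in S$. Since $Z_{lk}=-Z_{kl}$ and $w_{kl}Z_{kl}=1/r_{kl}$, we obtain
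\begin{gather}
\sum_{k\in S}m_kz_k=\sum_{k\in S,\ l\notin S}m_km_lZ_{kl},\label{eq:cut}\\
U_S=\sum_{k\in S}m_kw_{ko}\Big(z_k-\sum_{l\notin S}m_lZ_{kl}\Big).\label{eq:vir}
\end{gather}
Both identities also hold with $z$ and $w$ exchanged. Write $U$ for the potential $U_S$ of all five bodies, and put $\rho_k=z_kw_k$. Then
\begin{equation}\label{eq:UI}
\sum_km_kz_k=\sum_km_kw_k=0,\qquad U=\sum_km_k\rho_k=\sum_{k<l}m_km_l\,z_{kl}w_{kl}.
\end{equation}
All these identities are algebraic consequences of \eqref{eq:sys}.

\subsection{The curve}

\begin{lemma}\label{lem:curve}
Suppose that there are infinitely many normalized central configurations. Then there are a compact connected Riemann surface $X$ and meromorphic functions $z_k$, $w_k$ and $r_{kl}=r_{lk}\not\equiv0$ on $X$ that satisfy \eqref{eq:sys} and have the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Some $r_{kl}$ is not constant.
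\item $U$ is a real constant, and $U>N$.
\item If $\rho_k$ is constant, then either $\rho_k>0$ or $z_k\equiv w_k\equiv0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The normalized central configurations, together with their distances, form an infinite semialgebraic set. Such a set contains a non-constant arc whose coordinates are real analytic algebraic functions on an interval \cite[Prop.~2.9.10]{BCR98}. These functions generate over $\C$ a field of transcendence degree one, which is the field of meromorphic functions of a compact Riemann surface $X$. A rational identity between them holds on $X$ if and only if it holds on the arc.

The distances determine a normalized configuration up to reflection. This gives (a). On the arc $\rho_k=|q_k|^2$, which gives (c).

The equations \eqref{eq:sys} say that $q$ is a critical point of $U+\frac12\sum m_k|q_k|^2$. This function is therefore constant on the arc, and it equals $\frac32U$ there by \eqref{eq:UI}. Moreover, on the arc,
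\[
3U=\sum_{k<l}m_km_l\Big(\frac2{r_{kl}}+r_{kl}^2\Big)\ge3N .
\]
Equality would require ten distances equal to $1$, which is impossible in the plane.
\end{proof}

\section{The potential of two and of three bodies}\label{sec:est}

For $a,b>0$ with $a+b\le1$ put $\varphi(a,b)=ab\,(a+b)^{-1/3}$. The inequality $x^{2/3}y^{1/3}\le(2x+y)/3$, with $x=1$ and $y=1/(a+b)$, gives
\begin{equation}\label{eq:phi}
\varphi(a,b)\le ab+\frac{ab}{3(a+b)}(1-a-b)\le a(1-a).
\end{equation}
If $a$ is the total mass of a set of bodies, then $a(1-a)\le N$.

The next lemma concerns complex equilibria of three bodies in which the attraction between one body and the other two is weakened by a factor $\kappa$. We use it once, in \S\ref{ss:cross}.

\begin{lemma}\label{lem:three}
Let $\nu_0,\nu_1,\nu_2>0$, $\kappa_0=1$ and $0<\kappa_1=\kappa_2=\kappa\le\frac19$. For $e=0,1,2$ let $\xi_e,\eta_e,r_e\in\C^*$ satisfy $r_e^2=\xi_e\eta_e$ and $\sum\xi_e=\sum\eta_e=0$, and put $\tau_e=\kappa_e/r_e^3$. Suppose that
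\[
\lambda=\nu_e(1-\tau_e)\xi_e\qquad\text{and}\qquad\lambda'=\nu_e(1-\tau_e)\eta_e
\]
do not depend on $e$. Then $E=\sum\nu_e\kappa_e/r_e$ satisfies $|E|\le\nu_0+\nu_1+\nu_2$.
\end{lemma}

\begin{proof}
Since $\sum\nu_e(1-\tau_e)r_e^2=\lambda\sum\eta_e=0$, we also have $E=\sum\nu_er_e^2$. Put $A=|r_0|$, $B=|r_1|$ and $C=|r_2|$, where we may assume $B\ge C$. If $A,B\le1$, the second formula for $E$ gives the claim. Otherwise some $|\tau_e|<1$, so that $\lambda\lambda'\ne0$. The numbers
\[
x_e=\frac{|\lambda\lambda'|^{1/2}}{\nu_e(1-\tau_e)}
\]
then have sum $0$ and moduli $A$, $B$, $C$. If $|\tau_e|\le1$, then $|\arg x_e|\le\arcsin|\tau_e|$.

Let $A\ge1$. If $C<\kappa$, then $B>\frac89$ and $|\tau_1|<\frac12$. So $\operatorname{Re}x_0\ge0$ and $\operatorname{Re}x_1>\frac49$, whence $C>\frac49$, a contradiction. Thus $B\ge C\ge\kappa$, and the first formula for $E$ gives the claim.

Let $A<1<B$, so that $|\tau_1|<\frac19$. If $C>\frac12$, then $|\tau_2|<\frac89$ and $|\tau_1|^2+|\tau_2|^2<1$. The angle between $x_1$ and $x_2$ is then acute, and $A>B$, a contradiction. Hence $C\le\frac12$ and $B\le A+\frac12$. We average the two formulas for $E$ with the weight $\theta=1/(1+A+A^2)\in(\frac13,1)$, for which $\theta A^2+(1-\theta)/A=1$. This gives
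\[
|E|\le\nu_0+\nu_1g(B)+\nu_2g(C),\qquad g(x)=\theta x^2+(1-\theta)\kappa/x .
\]
Here $g(B)\le\theta(A+\frac12)^2+\frac19(1-\theta)=1-\frac34\theta+\frac19(1-\theta)<\frac56$. If $C\ge\kappa$, then $g(C)\le1$ and we are done. If $C<\kappa$, then $B<\frac{10}9$, and the equality $\nu_2|1-\tau_2|C=\nu_1|1-\tau_1|B$ gives
\[
\nu_2\kappa/C\le\nu_2C^2+\tfrac{10}9\nu_1BC\le\nu_2C^2+\tfrac16\nu_1 .
\]
So $\nu_2g(C)\le\nu_2+\frac16\nu_1$, and the claim follows again.
\end{proof}

\section{Types of far places}\label{sec:types}

In this section and the next, $X$ is as in Lemma~\ref{lem:curve}. A \emph{place} is a point $P$ of $X$. Let $t$ be a local parameter at $P$. The \emph{size} of a Laurent series $f$ in $t^{1/2}$ is $\sz f=2^{-\operatorname{ord}_tf}$, with $\sz0=0$. Thus $\sz f<1$ means that $f\to0$ at $P$. We use constantly that in a linear relation with nonzero constant coefficients no term \emph{dominates}, that is, has larger size than all the others.

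The substitution $(z,w)\mapsto(t^\gamma z,t^{-\gamma}w)$ preserves \eqref{eq:sys} and the $\rho_k$. We choose the half-integer $\gamma$ so that
\[
\max_k\sz{z_k}=\max_k\sz{w_k}=R ,
\]
and call $P$ \emph{far} if $R>1$. Every pole of a function $\rho_k$ or $r_{kl}$ is far.

\begin{proposition}\label{prop:types}
After a relabelling of the bodies and possibly an exchange of $z$ and $w$, every far place is of one of the following two types.
\begin{enumerate}[label=\textup{(\Alph*)}]
\item No $\rho_k$ has a pole. For a set $H$ equal to $\{1,2\}$ or $\{1,2,3\}$,
\[
\sz{z_k}=R,\ \ \sz{w_k}\le R^{-1}\quad(k\in H),\qquad \sz{w_k}=R,\ \ \sz{z_k}\le R^{-1}\quad(k=4,5),
\]
and $\sz{r_{kl}}=1$ for distinct $k,l\in H$. If $3\notin H$, then $\sz{z_3},\sz{w_3}<R$.
\item The functions $r_{13}$, $r_{23}$ and $\rho_3$ vanish at the place, $\rho_4$ and $\rho_5$ have no pole there, and $m_3<\min(m_1,m_2)$.
\end{enumerate}
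\end{proposition}

We fix a far place $P$. The proof occupies the rest of this section.

\subsection{Rows and columns}
Let $s$ be the power of $t^{1/2}$ of size $R$, and put $\hat z_k=\lim z_k/s$ and $\hat w_k=\lim w_k/s$. The level sets of $\hat z$ are the \emph{columns}, those of $\hat w$ are the \emph{rows}, and their nonempty intersections are the \emph{cells}. Since $\sum m_k\hat z_k=\sum m_k\hat w_k=0$, there are at least two columns and at least two rows.

An \emph{edge} is a pair $kl$ of bodies, and its \emph{length} is $\sz{r_{kl}}$. It is \emph{short} if its length is less than $1$, and \emph{long} if its length exceeds $1$. Long edges contribute nothing to the value of $U$ at $P$. An edge of length $\ell$ between different columns has
\begin{equation}\label{eq:sizes}
\sz{z_{kl}}=R,\qquad\sz{w_{kl}}=\frac{\ell^2}R,\qquad\sz{Z_{kl}}=\frac R{\ell^3},\qquad\sz{W_{kl}}=\frac1{R\ell}.
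\end{equation}
Between different rows the same holds with $z$ and $w$ exchanged. We call an edge
\begin{itemize}
\item \emph{horizontal} if it joins different columns and is not long; it then lies in a row;
\item \emph{vertical} if it joins different rows and is not long; it then lies in a column;
\item \emph{oblique} if it joins different rows and different columns; it then has length $R$, and $\sz{Z_{kl}}=\sz{W_{kl}}=R^{-2}$;
\item \emph{inner} if it lies in a cell.
\end{itemize}
An edge that is not short has $\sz{Z_{kl}}\le R$, with equality exactly when it is horizontal. So if no edge at $k$ is short, the leading terms of \eqref{eq:sys} are
\begin{equation}\label{eq:lead}
\hat z_k=\sum_{l:\ kl\text{ horizontal}}\frac{m_l\,\hat z_{kl}}{r_{kl}(P)^3},\qquad
\hat w_k=\sum_{l:\ kl\text{ vertical}}\frac{m_l\,\hat w_{kl}}{r_{kl}(P)^3}.
\end{equation}

\begin{lemma}\label{lem:cells}
There are a horizontal edge and a vertical edge. At most one edge is inner.
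\end{lemma}

\begin{proof}
By \eqref{eq:cut}, some edge leaving a column with $\hat z\ne0$ has $\sz{Z_{kl}}\ge R$. It is horizontal by \eqref{eq:sizes}. In the same way there is a vertical edge. Thus two cells share a row and two cells share a column. If there were at most three cells, exactly one pair of cells would differ in both row and column. Then $\sum m_km_l\hat z_{kl}\hat w_{kl}\ne0$, and $U$ would have a pole by \eqref{eq:UI}. So the five bodies occupy at least four cells.
\end{proof}

\begin{lemma}\label{lem:values}
\begin{enumerate}[label=\textup{(\alph*)}]
\item Suppose that no edge at $k$ or $l$ is short, and that $kl$ is the only horizontal edge at either body. Then $m_k\hat z_k+m_l\hat z_l=0$ and $|m_km_l/r_{kl}(P)|=\varphi(m_k,m_l)$. The same holds for vertical edges, with $\hat w$ for $\hat z$.
\item Suppose that there are exactly two rows, that no edge at $j$ is short, and that the row not containing $j$ has mass $\mu$ and no inner edge. Then exactly one edge $ja$ at $j$ is vertical, and $|m_jm_a/r_{ja}(P)|\le m_j(2m_a+\mu)/3$.
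\end{enumerate}
\end{lemma}

\begin{proof}
(a) The equations \eqref{eq:lead} for $k$ and $l$ give the first claim and $r_{kl}(P)^3=m_k+m_l$.

(b) The vertical edges at $j$ end in one cell, so there is at most one. For any $a$ in the other row, $\hat w_j=\sum_lm_l\hat w_{jl}=\mu\hat w_{ja}\ne0$. By \eqref{eq:lead} a vertical edge $ja$ exists, and $r_{ja}(P)^3=m_a/\mu$. Finally $m_a^{2/3}\mu^{1/3}\le(2m_a+\mu)/3$.
\end{proof}

\subsection{Places without short edges}\label{ss:noshort}
Suppose that no edge is short. We show that $P$ is of type (A). Now $kl$ is horizontal if and only if $\sz{w_{kl}}\le R^{-1}$. This inequality is an equivalence relation, whose classes we call \emph{horizontal lines}. By \eqref{eq:cut}, $\sum m_k\hat z_k=0$ on each horizontal line. Hence:
\begin{itemize}
\item[($*$)] a body with $\hat z\ne0$ shares its horizontal line with another such body.
\end{itemize}
The same holds for $\hat w$ and \emph{vertical lines}. A horizontal and a vertical line have at most one body in common.

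Suppose that the set $K$ of the bodies with $\hat z_k\hat w_k\ne0$ is not empty. By ($*$), every line that meets $K$ does so at least twice. So $K$ meets at least two lines of each kind and, as there are only five bodies, at most two. It is therefore a rectangle, say with horizontal edges $12$, $34$ and vertical edges $23$, $41$. If $\hat z_5\ne0$, then by ($*$) the body $5$ shares a row with a body of $K$, and so lies in $K$. Thus $\hat z_5=0$, likewise $\hat w_5=0$, and all edges other than the four sides are oblique. Lemma~\ref{lem:values}(a) applies to each side. It gives $m_1\hat z_1+m_2\hat z_2=0=m_4\hat z_1+m_3\hat z_2$, so that $m_1m_3=m_2m_4$. Consequently $m_1m_2(m_3+m_4)/(m_1+m_2)=m_1m_3$, and by \eqref{eq:phi}
\[
\varphi(m_1,m_2)\le m_1m_2+\tfrac13m_1m_3+\tfrac13m_1m_5 .
\]
Summing over the cyclic permutations of $1,2,3,4$ gives $|U|\le N$, against Lemma~\ref{lem:curve}(b). (The rectangle is diagram~$3$ of \cite{AK12}, which is excluded in \cite{LL26} by the same lower bound.)

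So the sets $H=\{k:\hat z_k\ne0\}$ and $V=\{k:\hat w_k\ne0\}$ are disjoint. Each has at least two elements, hence at most three. By ($*$), $H$ lies on one horizontal line. Every edge at a body $k\in H$ therefore joins different columns, and its $w$-equation with \eqref{eq:sizes} gives $\sz{w_k}\le R^{-1}$. Likewise $\sz{z_k}\le R^{-1}$ for $k\in V$. Thus at least four of the $\rho_k$ are finite at $P$, and so is the fifth, by \eqref{eq:UI}. One of $H$ and $V$ has exactly two elements. This is type (A).

\subsection{Places with a short edge}\label{ss:short}
From now on some edge is short. Let $\delta<1$ be the least length of an edge. Since $U$ is constant, two edges have length $\delta$, and one of them is not inner. Exchanging $z$ and $w$ if necessary, we assume that it is horizontal. The next argument is in the spirit of the rules of \cite[\S3]{AK12}.

\begin{lemma}\label{lem:triangle}
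There is a triangle whose three edges are horizontal and have length $\delta$. An inner edge $kl$ has $\sz{w_{kl}}>\delta^2/R$.
\end{lemma}

\begin{proof}
By \eqref{eq:sizes}, every edge that is not inner has $\sz{Z_{kl}}\le R\delta^{-3}$, with equality exactly for the horizontal edges of length $\delta$. The inner edge, if there is one, obeys the same bound, since otherwise it would dominate the $z$-equations of its ends. As $\sz{Z_{kl}}=\sz{z_{kl}}^{-1/2}\sz{w_{kl}}^{-3/2}$, it follows that every edge with $\sz{w_{kl}}\le\delta^2/R$ is horizontal of length $\delta$. This proves the second claim.

By the $z$-equations, the graph of the edges with $\sz{Z_{kl}}=R\delta^{-3}$ has no vertex of degree one. So it contains a cycle. The cycle has two consecutive edges $jk$, $jl$ that are not inner, and these are horizontal of length $\delta$. Then $\sz{w_{kl}}\le\delta^2/R$, and $kl$ completes the triangle.
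\end{proof}

Let this triangle be $T=\{1,2,3\}$, and put $\mu=m_1+m_2+m_3$. Its bodies lie in one row and in three different columns. We apply \eqref{eq:vir} with $S=T$ and $o=3$. For $k=1,2$ we have $\sz{w_{k3}}=\delta^2/R$, and hence
\begin{equation}\label{eq:small}
w_{k3}z_k\to0,\qquad w_{k3}Z_{kj}\to0\quad\text{if $j$ is not in the row of $T$},
\end{equation}
the latter because $\sz{Z_{kj}}\le1/(R\delta)$. In particular $U_T\to0$ if neither $4$ nor $5$ is in the row of $T$. They are not both in it, so there are three cases.

\medskip
\emph{Case 1: the row of $T$ is $Q=\{1,2,3,4\}$.} There are two rows, so all $\hat w_k$ are nonzero. Suppose that an edge at $5$ is short. By the $w$-equation of $5$, the least length of an edge at $5$ is attained by two vertical edges $k5$, $l5$. Then $kl$ is inner, with $\sz{z_{kl}}\le\sz{z_{k5}}$ and $\sz{w_{kl}}<\sz{w_{k5}}$. Thus:
\begin{itemize}
\item[($**$)] if an edge at $5$ is short, there is an inner edge shorter than all edges at $5$.
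\end{itemize}

We show that there is no inner edge. Otherwise we may assume that it is $34$. For $k=1,2$, Lemma~\ref{lem:triangle} gives $\sz{w_{k3}}<\sz{w_{34}}=\sz{w_{k4}}$, while $\sz{z_{34}}<R=\sz{z_{k4}}$. So $k4$ is longer than $34$, and $\sz{w_{k3}Z_{k4}}<\sz{1/r_{k4}}<\sz{1/r_{34}}$. If $34$ were short, then \eqref{eq:vir} and \eqref{eq:small} would give $\sz{U_T}<\sz{1/r_{34}}$. By ($**$), the term $m_3m_4/r_{34}$ would then produce a pole of $U$. Hence none of $14$, $24$, $34$ is short. These three edges have $\sz{W_{k4}}<R$ and $\sz{z_{k4}}>R^{-1}$. Now \eqref{eq:cut} in $w$, for $S=\{4\}$ and for $S=T$, shows that $45$ and some $k5$ with $k\in T$ are vertical. Then $\sz{z_{k4}}\le R^{-1}$, a contradiction.

By ($**$), no edge at $5$ is short. By Lemma~\ref{lem:values}(b), exactly one edge $o5$ is vertical, and the other edges at $5$ are long. Apply \eqref{eq:cut} in $w$ to whichever of $T$ and $\{4\}$ does not contain $o$. It gives an edge $k4$ with $k\in T$ and $\sz{W_{k4}}\ge R$. By \eqref{eq:sizes} this edge is short and horizontal. So $\sz{w_{kl}}<R^{-1}$ for all $k,l\in Q$, and $U_Q\to0$ by \eqref{eq:vir}. Lemma~\ref{lem:values}(b) now gives $|U|\le m_5(1-m_5)\le N$. This case does not occur.

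\medskip
\emph{Case 2: $T$ is a row, and $4$ and $5$ lie in different columns.} Let $\ell$ be the least length of an edge at $4$ or $5$, attained, say, at $4$, and suppose that $\ell<1$. If $45$ has length $\ell$, then $Z_{45}$ dominates the $z$-equation of $4$, by \eqref{eq:sizes}. If $4a$ with $a\in T$ has length $\ell$, then $W_{4a}$ dominates the $w$-equation of $4$, since the other edges at $4$ join different columns. So no edge at $4$ or $5$ is short.

One of $\hat z_4$, $\hat z_5$ is nonzero. By \eqref{eq:lead}, the edge $45$ is horizontal, and there are exactly two rows. Lemma~\ref{lem:values}(b) gives vertical edges $4a$ and $5b$, with $a\ne b$ in $T$. As $U_T\to0$, Lemma~\ref{lem:values} and \eqref{eq:phi} give, with $m_*=\min(m_4,m_5)$,
\[
|U|\le\mu(m_4+m_5)-\tfrac23\big(m_4(\mu-m_a)+m_5(\mu-m_b)\big)+m_4m_5+\tfrac13m_*\mu .
\]
Here $m_4(\mu-m_a)+m_5(\mu-m_b)\ge m_*(2\mu-m_a-m_b)\ge m_*\mu$. So $|U|\le\mu(m_4+m_5)+m_4m_5\le N$. This case does not occur either.

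\medskip
\emph{Case 3: $T$ is a row, and $4$ and $5$ lie in one column.} We number $T$ so that $1$ and $2$ are not in this column, and put $S=\{3,4,5\}$. The edges $14$, $15$, $24$, $25$ are oblique, so that $U_S\to U$.

If one of $W_{34}$, $W_{35}$, $W_{45}$ has size greater than $R$, then all three do, by the $w$-equations of $4$ and $5$. The edges $34$ and $35$ are then short and vertical, and \eqref{eq:vir}, with $o=3$ and with $z$ and $w$ exchanged, gives $U_S\to0$. This is impossible. Hence $34$ and $35$ are not short. Neither is $45$, since $U_S$ is finite at $P$.

Suppose that $34$ and $35$ are long. Then $45$ is the only possible vertical edge. Lemmas~\ref{lem:cells} and~\ref{lem:values}(a) give $|U|=\varphi(m_4,m_5)\le N$, a contradiction.

Suppose that exactly one of them, say $35$, is long. Then $\sz{z_{34}}=R^{-1}<\sz{z_{35}}=\sz{z_{45}}$, so $34$ is the only vertical edge. By \eqref{eq:lead}, $\hat w_5=0$ and $\hat w_4=m_3\hat w_{43}/r_{34}(P)^3\ne0$. Thus $45$ joins different rows and is long. From $\mu\hat w_3+m_4\hat w_4=0$ we obtain $r_{34}(P)^3=m_3(\mu+m_4)/\mu$. Hence $|U|=m_4m_3^{2/3}\mu^{1/3}(\mu+m_4)^{-1/3}\le\varphi(\mu,m_4)\le N$, again a contradiction.

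So $34$ and $35$ have length $1$. Then $\sz{z_{45}}\le R^{-1}$, and since $45$ is not short, all three edges of $S$ are vertical of length $1$.

\subsection{Two triangles with a common body}\label{ss:cross}
We show that the place left by Case~3 is of type (B). The $z$-equations of $4$ and $5$ give $\sz{z_4},\sz{z_5}\le R^{-1}$, and hence $\sz{z_3}\le R^{-1}$. So $\rho_3$, $\rho_4$ and $\rho_5$ are finite at $P$. The edges $13$ and $23$ are short. It remains to prove the inequality for the masses and that $\hat w_3=0$.

\emph{The masses.} The relation that we derive here is \cite[(20)]{AK12}; the same derivation, with the consequence $m_3<\min(m_1,m_2)$, is in \cite[Lemma~3.7]{Tom26b}. Put $n=m_1+m_2$. Since $\hat z_3=\hat z_4=\hat z_5=0$, we have $\hat z_{13}=m_2\hat z_{12}/n$ and $\hat z_{23}=-m_1\hat z_{12}/n$. Let $\alpha$ and $\beta$ be the limits of $r_{13}/r_{12}$ and $r_{23}/r_{12}$. The terms of size $R\delta^{-3}$ in the $z$-equations of $1$ and $2$, and the leading terms of $w_{12}=w_{13}-w_{23}$ with $w_{kl}=r_{kl}^2/z_{kl}$, give
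\[
\alpha^3=\beta^3=-m_3/n,\qquad m_1\alpha^2+m_2\beta^2=m_1m_2/n .
\]
So $\alpha^2$ and $\beta^2$ are $\omega=(m_3/n)^{2/3}$ times cube roots of unity. A combination of two cube roots of unity with positive coefficients is a positive number only if both are $1$. Hence $\omega=m_1m_2/n^2\le\frac14$, and $m_3=n\omega^{3/2}$ satisfies
\begin{equation}\label{eq:mass}
m_3<m_1m_2/n<\min(m_1,m_2),\qquad \kappa:=m_3/\mu\le\tfrac19 .
\end{equation}

\emph{The common body.} Suppose that $\hat w_3\ne0$. For $k\in S$ put $\tilde z_k=\lim sz_k$, and write $r_{kl}$ for $r_{kl}(P)$, so that $r_{kl}^2=\tilde z_{kl}\hat w_{kl}$ in $S$. The two versions of \eqref{eq:vir} for $S$, with $o=3$, give
\[
\sum_{k=4,5}m_k\hat w_{k3}\tilde z_k=U=\sum_{k=4,5}m_k\tilde z_{k3}\hat w_k .
\]
Since $\mu\hat w_3+m_4\hat w_4+m_5\hat w_5=0$ and $\hat w_3\ne0$, it follows that $\mu\tilde z_3+m_4\tilde z_4+m_5\tilde z_5=0$. Thus $\tilde z_4=\mu\tilde z_{43}+m_5\tilde z_{45}$, while the $z$-equation of $4$ gives $\tilde z_4=m_3\tilde z_{43}r_{34}^{-3}+m_5\tilde z_{45}r_{45}^{-3}$. Together with the same relations for the body $5$, this says that
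\[
m_4m_5(1-r_{45}^{-3})\,\tilde z_{45}=\mu m_4(1-\kappa r_{34}^{-3})\,\tilde z_{34}=\mu m_5(1-\kappa r_{35}^{-3})\,\tilde z_{53}.
\]
The $w$-equations give the same with $\hat w$ for $\tilde z$. By \eqref{eq:mass}, Lemma~\ref{lem:three} applies to the edges $45$, $34$, $53$ with the weights $m_4m_5$, $\mu m_4$, $\mu m_5$, and its $E$ is $U$. So $|U|\le m_4m_5+\mu(m_4+m_5)\le N$, which is false. Hence $\hat w_3=0$ and $\rho_3\to0$. This proves Proposition~\ref{prop:types}.\qed

\section{Bodies on fixed circles}\label{sec:circles}

\begin{proposition}\label{prop:B}
All $\rho_k$ are constant, and no place is of type \textup{(B)}.
\end{proposition}

\begin{proof}
Suppose that $\rho_3$ is constant, in the labelling of a place of type (B). Then $\rho_3\equiv0$, and Lemma~\ref{lem:curve}(c) gives $z_3\equiv w_3\equiv0$. Hence $\rho_1=r_{13}^2$ and $\rho_2=r_{23}^2$. These two functions vanish at the place, but not identically.

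If some $\rho_k$ is not constant, choose such a body $k$ of least mass, and a pole of $\rho_k$. By Proposition~\ref{prop:types} the pole is of type (B), with $k\in\{1,2\}$ and $m_3<m_k$. So $\rho_3$ is constant, and by the first paragraph $\rho_k$ vanishes at its pole, which is absurd. Thus all $\rho_k$ are constant. The first paragraph then excludes type (B).
\end{proof}

\begin{proposition}\label{prop:A}
No place is of type \textup{(A)}.
\end{proposition}

\begin{proof}
Let $P$ be of type (A), and put $T=\{1,2,3\}$ and $\mu=m_1+m_2+m_3$. For $k\in H$ the constant $\rho_k$ is positive, by Lemma~\ref{lem:curve}(c). So $w_k=\rho_k/z_k$ has size $R^{-1}$.

\emph{Step 1: if $3\notin H$, then $z_3\equiv w_3\equiv0$.} Otherwise $\rho_3>0$ and $\sz{z_3}\sz{w_3}=1$, so both sizes lie strictly between $R^{-1}$ and $R$. Then $\sz{w_{3k}}=\sz{w_3}$ for $k=1,2$ and $\sz{z_{3k}}=\sz{z_3}$ for $k=4,5$, and all four edges at $3$ are long. From $Z_{3k}=1/(r_{3k}w_{3k})=z_{3k}/r_{3k}^3$ we get $\sz{Z_{3k}}<\sz{z_3}$ for all $k\ne3$. This contradicts the $z$-equation of $3$.

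\emph{Step 2: the two errors.} For $k\in H$ put
\[
e_k=1-\sum_{l\in T\setminus k}m_l\frac{1-z_l/z_k}{r_{kl}^3},\qquad f_k=1-\sum_{l\in T\setminus k}m_l\frac{1-w_l/w_k}{r_{kl}^3}.
\]
By \eqref{eq:sys}, $z_ke_k=m_4Z_{k4}+m_5Z_{k5}$ and $w_kf_k=m_4W_{k4}+m_5W_{k5}$. The four terms on the right have size $R^{-2}$. The last two do not cancel at leading order, by an argument of \cite{AK12}: we have $W_{kj}^2=z_{kj}^{-3}w_{kj}^{-1}$, so $(W_{k4}/W_{k5})^2$ tends to $\hat w_5/\hat w_4=-m_4/m_5$, and the limit of $W_{k4}/W_{k5}$ is not real. Therefore
\begin{equation}\label{eq:errors}
\sz{e_k}\le R^{-3},\qquad\sz{f_k}=R^{-1}\qquad(k\in H).
\end{equation}

Let $u=(z_k/z_1)_{k\in H\setminus1}$ and $u^0=u(P)$. As the $\rho_k$ are constant, the ratios $z_l/z_k$, $w_l/w_k$ above and the squares $r_{kl}^2$ for $k,l\in T$ are rational functions of $u$. They are finite at $u^0$, and the squares do not vanish there. We take their local square roots with the values $r_{kl}(P)$. Then $e=(e_k)$ and $f=(f_k)$ are holomorphic functions of $u$ near $u^0$, and they vanish at $u^0$. We show that the differential of $e$ at $u^0$ is injective. This gives $|f(u)|=O(|u-u^0|)=O(|e(u)|)$, in contradiction with \eqref{eq:errors}.

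\emph{Step 3: injectivity for $H=\{1,2\}$.} By Step 1, $c_k=1-m_3r_{k3}^{-3}$ is constant for $k=1,2$, and
\[
e_1=c_1-m_2(1-u)r_{12}^{-3},\qquad e_2=c_2-m_1(1-u^{-1})r_{12}^{-3}.
\]
Since $u^0=-m_1/m_2$ and $e_2(u^0)=0$, we have $c_2\ne0$. Differentiating the identity $m_1e_1+m_2ue_2=m_1c_1+m_2c_2u$ at $u^0$ shows that $e'(u^0)\ne0$.

\emph{Step 4: injectivity for $H=T$.} Put $\xi=(1,u_2,u_3)$ and $\eta_k=\rho_k/\xi_k$, so that $r_{kl}^2=\xi_{kl}\eta_{kl}$. We evaluate at $u^0$, and a dot denotes the derivative along a vector in the kernel of the differential. Write $\dot\xi_k=\theta_k\xi_k$, so that $\dot\eta_k=-\theta_k\eta_k$ and
\begin{equation}\label{eq:rdot}
2r_{kl}\dot r_{kl}=-(\theta_k-\theta_l)(\xi_k\eta_l-\xi_l\eta_k).
\end{equation}
As $\theta_1=0$, we have to show that the $\theta_k$ are equal. With $\sigma_{kl}=\mu^{-1}-r_{kl}^{-3}$,
\[
\xi_ke_k=\mu^{-1}\sum_{l\in T}m_l\xi_l+\sum_{l\in T\setminus k}m_l\sigma_{kl}\xi_{kl},
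\]
and likewise for $\eta_kf_k$. We have $e=\dot e=f=0$. Summing with the weights $m_k$ shows that $\xi$, $\dot\xi$ and $\eta$ lie in the plane $\Pi=\{h\in\C^3:\sum m_kh_k=0\}$. Let $(j,k,l)$ run over the cyclic permutations of $(1,2,3)$. The equations then say that each of
\[
\sigma_{kl}\xi_{kl}/m_j,\qquad(\dot\sigma_{kl}\xi_{kl}+\sigma_{kl}\dot\xi_{kl})/m_j,\qquad\sigma_{kl}\eta_{kl}/m_j
\]
is independent of $j$. Let $L$ be the space of the $h\in\Pi$ for which $\sigma_{kl}h_{kl}/m_j$ is independent of $j$. It contains $\xi$ and $\eta$. If $L=\Pi$, then all $\sigma_{kl}$ vanish, as we see from the vectors with exactly two equal entries.

Suppose that $\eta=b\xi$ with $b\in\C^*$. Since $b\xi_k^2=\rho_k>0$ and $\xi_1=1$, the $\xi_k$ are real, and they are distinct. So the three moduli $|r_{kl}|$ are not all equal, some $\sigma_{kl}$ is nonzero, and $L=\C\xi$. By \eqref{eq:rdot}, $\dot\sigma_{kl}=0$. Hence $\dot\xi\in L$, and the $\theta_k$ are equal.

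Suppose that $\xi$ and $\eta$ are independent. Then $L=\Pi$ and all $r_{kl}^3=\mu$. The vectors $\xi$ and $\eta$ are orthogonal to $(m_j)$, and the vectors $\theta$ and $(1,1,1)$ are orthogonal to $(m_j\xi_j)$. Taking cross products, we find numbers $a\ne0$ and $c$ with
\[
\xi_k\eta_l-\xi_l\eta_k=a\,m_j,\qquad\theta_k-\theta_l=c\,m_j\xi_j .
\]
By \eqref{eq:rdot},
\[
\frac{\dot\sigma_{kl}\xi_{kl}}{m_j}=-\frac{3ac}{2\mu}\cdot\frac{m_j\xi_j}{\eta_{kl}},
\]
and this is independent of $j$. If $c\ne0$, then $m_j\xi_j=d\,\eta_{kl}$ for a number $d$, so that $\sum m_j\rho_j=d\sum\eta_j\eta_{kl}=0$. But the $\rho_j$ are positive. Hence $c=0$, and the $\theta_k$ are equal.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Suppose that there are infinitely many similarity classes. Each contains a normalized configuration, so Lemma~\ref{lem:curve} gives a compact Riemann surface $X$ on which some $r_{kl}$ is not constant. This function has a pole, which is a far place. By Proposition~\ref{prop:types} the place is of type (A) or (B). Propositions~\ref{prop:B} and~\ref{prop:A} exclude both.\qed

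\medskip
The bound $U>N$ cannot be omitted. Albouy and Kaloshin \cite{AK12}, modifying an example of Roberts \cite{Rob99}, found a curve of solutions of \eqref{eq:sys} with the masses $(m,m,m,m,m/4)$, where $m=4/17$, and with negative distances $r_{k5}$. On it $U=2\cdot17^{1/3}m^2$, which is less than $N=7m^2$.

\section*{Use of AI tools}
An AI system found this proof and wrote the text. No step depends on a machine computation, and the proof has not been formalized.

\end{document}
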